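\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}\newcommand{\FL}{\mathcal FL}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}\newcommand{\ka}{\kappa}\newcommand{\vs}{\varsigma}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

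\title[Invariant measures for complex valued mKdV]{Invariant measures for the
complex valued modified KdV equation down to white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic complex valued mKdV equation with renormalized mass and
momentum. For every real $s>0$ and both signs of the nonlinearity we construct an
invariant probability measure equivalent to the Gaussian measure with covariance
$(1-\partial_x^2)^{-s}$. Invariant measures of this type were known for integers
$s\ge1$. In the defocusing case we also reach $s=0$: we construct the flow on
white noise and prove that white noise is invariant. The deterministic input is
global well-posedness for large data in every Fourier--Lebesgue space $\FL^p$,
$2\le p<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The results in brief}
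The cubic Schr\"odinger equation $i\partial_tu+\partial_x^2u=2\sigma|u|^2u$ on
$\T=\R/2\pi\Z$, with $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing), has a
sequence of conserved energies $E_1,E_2,\dots$; see \cite{FT}. The leading part
of $E_{2n+1}$ is $\|\partial_x^nu\|_{L^2}^2$, and $E_4$ generates the complex
valued modified KdV equation
\begin{equation}\label{mkdv}
\partial_tu+\partial_x^3u=6\sigma|u|^2\partial_xu .
\end{equation}
Below $H^{1/2}$ the momentum can be infinite, and \eqref{mkdv} is ill-posed.
Following Chapouto \cite{Ch21}, one replaces it by
\begin{equation}\label{mkdv2}
\partial_tu+\partial_x^3u=6\sigma\big((|u|^2-M)\partial_xu-iPu\big),\qquad
M=\sum_k|\hat u(k)|^2,\quad P=\sum_kk|\hat u(k)|^2 .
\end{equation}
In $H^{1/2}$ the two equations are equivalent: $u$ solves \eqref{mkdv2} exactly
when
\begin{equation}\label{gauge}
e^{6i\sigma Pt}\,u(t,x+6\sigma Mt)
\end{equation}
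solves \eqref{mkdv}. For $s\ge0$ let $\mu_s$ be the law of
\[
\sum_{k\in\Z}\frac{g_k(\omega)}{\langle k\rangle^s}e^{ikx},
\]
where the $g_k$ are independent standard complex Gaussians. Their variance is set
to one only to lighten the notation; the proofs apply to any common variance. The
measure $\mu_s$ is carried by $H^\vs$ for $\vs<s-\frac12$ and by $\FL^p$ for
$p>1/s$, and $\mu_0$ is white noise.

Kenig, Nahmod, Pavlovi\'c, Staffilani and Visciglia \cite{KNPSV} proved that, for
each integer $n\ge2$, weighted versions of $\mu_n$ built from $E_{2n+1}$ are
invariant under \eqref{mkdv}. Lee, Pavlovi\'c, Staffilani and Visciglia
\cite{LPSV} obtained the case $n=1$ for \eqref{mkdv2}. We prove the following.
\begin{enumerate}
\item[(i)] Equation \eqref{mkdv2} is globally well-posed in $\FL^p$ for
$2\le p<\infty$, for both signs.
\item[(ii)] For every real $s>0$ and both signs, it has an invariant measure
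equivalent to $\mu_s$.
\item[(iii)] For $\sigma=1$ it has a flow on white noise, and white noise is
invariant.
\end{enumerate}
For the defocusing equation, which is the one studied in \cite{KNPSV}, this
covers the whole range $s\ge0$.

\subsection{The deterministic result}

\begin{thm}\label{det}
Let $\sigma=\pm1$ and $2\le p<\infty$. There is a unique continuous map
$(t,u_0)\mapsto\Phi(t)u_0$ from $\R\times\FL^p$ to $\FL^p$ which gives the
classical solution of \eqref{mkdv2} when $u_0$ is smooth. It is a flow, and the
orbit of every compact set is relatively compact. For every real $s\ge0$ it
restricts to a continuous flow on $H^s$, and
\[
\sup_{t\in\R}\|\Phi(t)u_0\|_{H^s}\le C\big(s,\|u_0\|_{H^s}\big).
\]
\end{thm}

Chapouto \cite{Ch21,Ch23} treated \eqref{mkdv2} for data with half a derivative
in $\FL^p$. For real valued data, well-posedness in $L^2$ is due to Kappeler and
Topalov \cite{KT} for $\sigma=1$ and to Forlano \cite{Fo} for both signs.
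Kappeler and Molnar \cite{KM} proved well-posedness in $\FL^p$ for real valued
data, locally in time for $\sigma=1$ and globally for small data. Their analysis
of the frequencies allows complex valued defocusing potentials. Hence for
$\sigma=1$ the $L^2$ statement and the local statement in $\FL^p$ are essentially
contained in their work. What is new in Theorem \ref{det} is the global result
for large data and both signs. For uniform bounds on fractional Sobolev norms see
\cite{KST,KVZ}, and \cite{KoT} on the line.

\subsection{The probabilistic results}

\begin{thm}\label{prob}
Let $\sigma=\pm1$ and $s>0$, and let $2\le p<\infty$ with $p>1/s$. There is a
probability measure $\rho_s$ on $\FL^p$ such that:
\begin{enumerate}
\item[(i)] $\rho_s$ and $\mu_s$ have the same null sets;
\item[(ii)] $\rho_s$ is invariant under $\Phi(t)$ for every $t\in\R$;
\item[(iii)] if $s>1$, then $\rho_s$ is also invariant under the flow
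\eqref{gauge} of \eqref{mkdv}.
\end{enumerate}
\end{thm}

\begin{thm}\label{white}
Let $\sigma=1$, let $u$ have law $\mu_0$, and put
$u_\eps=(1-\eps^2\partial_x^2)^{-1/2}u$, which lies in $L^2$ almost surely. For
every $\vs>\frac12$ and $t_0>0$, the solutions $\Phi(t)u_\eps$ converge in
probability in $C([-t_0,t_0];H^{-\vs})$ as $\eps\to0$. The limit $\Psi(t)u$
satisfies, for all $t,t'\in\R$,
\[
\Psi(t)_*\mu_0=\mu_0,\qquad
\Psi(t+t')=\Psi(t)\circ\Psi(t')\quad\mu_0\text{-almost surely}.
\]
\end{thm}

We add a few comments.
\begin{enumerate}
\item By Theorem \ref{det}, for $s>\frac12$ almost every orbit is bounded in
$H^\vs$ for all $\vs<s-\frac12$. This replaces the logarithmic bound of
\cite{KNPSV}. For $s\le\frac12$ typical data have infinite mass.
\item Theorem \ref{prob} implies that $\mu_s$ is quasi-invariant for every $s>0$.
\item We do not prove Theorem \ref{white} for $\sigma=-1$, or for other
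regularizations of the noise. In all three theorems rough solutions are limits of
regular ones, and we claim no uniqueness among distributional solutions.
\end{enumerate}

The study of such measures goes back to Bourgain \cite{Bo} and Zhidkov \cite{Zh}.
The closest result at fractional $s$ is that of Chapouto and Forlano \cite{CF},
who treat $\frac12<s<1$ for the real valued defocusing mKdV and the defocusing
NLS. White noise is invariant for KdV \cite{QV,Oh,KMV}. Oh, Quastel and Valk\'o
\cite{OQV} exhibited it as a weak limit of invariant measures for mKdV and NLS,
and we use their interpolating measures in Section \ref{sec:white}. Deya
\cite{De} has recently constructed the flow of the renormalized defocusing NLS on
white noise, as a limit of Galerkin approximations, by building Birkhoff type
coordinates on the noise. That work does not cover mKdV, and we do not use it.

We write the vector field of \eqref{mkdv2} as a contour integral with weight
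$\theta^3$, where $\theta$ is the quasimomentum, and split it into commuting
pieces, one for each spectral gap. Near the $k$-th gap
\begin{equation}\label{cube}
\theta^3=k^3+3k^2(\theta-k)+\big[3k(\theta-k)^2+(\theta-k)^3\big].
\end{equation}
The first two terms generate periodic flows, so their large coefficients are
harmless. The bracket has size $|k|$, and we find an observable that the $k$-th
gap moves with speed $O(k^{-2})$. The resulting series $\sum|k|^{-1}$ is
borderline. In $\FL^p$ it converges because the Fourier coefficients decay. For
white noise it converges because distant gaps decorrelate and the means of
opposite gaps cancel.

Several ingredients come from earlier work. Approximation by commuting flows is
due to Killip and Vi\c san \cite{KV}; see \cite{HKV} for mKdV and \cite{KMV} for
its use with an invariant measure. Expansions of powers of the quasimomentum gap
by gap are used in \cite{KM}. Proposition \ref{compact} adapts the a priori
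bounds of Oh and Wang \cite{OW}, and the energies in Proposition \ref{energy} are
modelled on \cite{KVZ,KoT,CF}.

\subsection{Organization of the paper}
Section \ref{sec:flows} introduces the commuting flows and Section
\ref{sec:cons} their conserved quantities. Theorems \ref{det}, \ref{prob} and
\ref{white} are proved in Sections \ref{sec:det}, \ref{sec:prob} and
\ref{sec:white}.

\subsection{Notation}
\begin{itemize}
\item $\fint$ is the mean over $\T$, $\hat f(k)=\fint fe^{-ikx}$, and
$\langle k\rangle=(1+k^2)^{1/2}$.
\item $\|f\|_p=\|\hat f\|_{\ell^p}$ is the norm of $\FL^p$, so that
$\|fg\|_p\le\|f\|_p\|g\|_1$. Lebesgue norms are written $\|f\|_{L^p}$, and
$\|f\|_{H^s}^2=\sum\langle k\rangle^{2s}|\hat f(k)|^2$.
\item For dyadic $L$, $\Pi_L$ projects on $|k|<L$. We put $Q_1=\Pi_1$ and
$Q_L=\Pi_L-\Pi_{L/2}$.
\item $e^{tX}$ is the flow of a vector field $X$, and $XF$ is the derivative of
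$F$ along $X$.
\end{itemize}

\section{Commuting flows}\label{sec:flows}

\subsection{Monodromy and Riccati equations}
Put $q=u$ and $r=\sigma\bar u$. A function of $u$ is called analytic if it extends
holomorphically to independent pairs $(q,r)$. The estimates of Lemma \ref{ric} and
Proposition \ref{energy} hold for such pairs, with each norm of $u$ read as the
sum of the norms of $q$ and $\bar r$.

For $u\in L^2$ let $T(x,y;\la)$ solve $\partial_xT=U(\la)T$, $T(y,y)=I$, and set
\[
U(\la)=\begin{pmatrix}i\la/2&q\\ r&-i\la/2\end{pmatrix},\quad
\cM(x)=T(x+2\pi,x),\quad\Delta=\tfrac12\operatorname{tr}\cM,\quad
N=-i(\cM-\Delta I).
\]
These are entire in $\la$ and analytic in $u$, and $\partial_xN=[U,N]$. Where
$\Delta^2\neq1$ we choose a branch $\theta$ with $\Delta=\cos\pi\theta$ and put
\[
G=\frac N{\sin\pi\theta}=\begin{pmatrix}a&b\\ c&-a\end{pmatrix}.
\]
Then $G^2=I$, $\cM=e^{i\pi\theta G}$ and
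\begin{equation}\label{abc}
\partial_xa=qc-rb,\qquad\partial_xb=i\la b-2qa,\qquad\partial_xc=-i\la c+2ra .
\end{equation}
Duhamel's formula gives $\delta\Delta=\frac i2\int_\T\operatorname{tr}(N\delta U)$,
that is,
\begin{equation}\label{var}
\delta\theta=\fint(a\,\delta\la-ic\,\delta q-ib\,\delta r).
\end{equation}
Periodic solutions $w,v$, with $vw\ne1$, of
\begin{equation}\label{riccati}
\partial_xw=r-i\la w-qw^2,\qquad\partial_xv=q+i\la v-rv^2
\end{equation}
give the Floquet solutions $(1,w)e^{\int(i\la/2+qw)}$ and
$(v,1)e^{\int(-i\la/2+rv)}$. We can then take
\begin{equation}\label{thetaG}
\theta=\la-2i\fint qw,\qquad
G=\frac1{1-vw}\begin{pmatrix}1+vw&-2v\\2w&-1-vw\end{pmatrix}.
\end{equation}
We use \eqref{thetaG} to define $\theta$ and $G$ for $u\in\FL^p$. Let
$\Lambda=\{\la:\operatorname{dist}(\la,\Z)\ge\frac14\}$ and
$\cR=(\partial_x+i\la)^{-1}$, with transpose $\cR^t$. For $\la\in\Lambda$ put
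\[
e(\la)=\sum_k\frac{|\hat u(k)|}{|k-\la|},\qquad
d(\la)=\sup_{\xi\in\R}\sum_k\frac{|\hat u(k)|}{1+|\Im\la|+|k-\xi|}.
\]
By H\"older's inequality, $e\lesssim d\lesssim\langle\Im\la\rangle^{-1/p}\|u\|_p$.

\begin{lemma}\label{ric}
There is $c_0>0$ with the following property. If $\la\in\Lambda$ and
$e(1+d)\le c_0$, then \eqref{riccati} has solutions $w,v\in\FL^1$, analytic in
$(\la,u)$, with
\[
\|w\|_1+\|v\|_1+\|G-\operatorname{diag}(1,-1)\|_1\lesssim e,\qquad
|\theta-\la|\lesssim\|u\|_\infty e .
\]
Moreover $\theta(\bar\la)=\overline{\theta(\la)}$ when $r=\sigma\bar q$, and
\begin{equation}\label{quad}
\theta=\la+2\sigma\sum_k\frac{|\hat u(k)|^2}{k-\la}+\cN(\la),\qquad
\cN=2i\fint(\cR^tq)\,q\,w^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\cR r\|_1=e$ and $\|\cR(qg)\|_1\lesssim d\|g\|_1$. So
$w\mapsto\cR(r-qw^2)$ is a contraction of the ball of radius $2e$ in $\FL^1$, and
the same argument gives $v$. The bounds and \eqref{quad} follow from
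\eqref{thetaG}. Finally $v(\la)=\sigma\overline{w(\bar\la)}$ by uniqueness, and
$qw+rv=-\partial_x\log(1-vw)$ has mean zero. This gives the symmetry.
\end{proof}

On a compact subset of $\FL^p$, $e(\la)\to0$ uniformly as $|\la|\to\infty$ in
$\Lambda$, because this holds for trigonometric polynomials. Hence there is $K_0$
such that, on a neighborhood of the compact set, Lemma \ref{ric} applies and
$|\theta-\la|\le\frac18$ whenever $\la\in\Lambda$ and $|\la|\ge K_0$.

For smooth $u$ and large $\la\in\Lambda$ the contraction also works in every
$H^m$, $m\ge1$. Indeed $\cR$ is uniformly bounded on $H^m$ and
$\|\cR r\|_{H^m}\lesssim|\la|^{-1}\|r\|_{H^{m+1}}$. Iterating
$w=(i\la)^{-1}(r-qw^2-\partial_xw)$, and likewise for $v$, gives asymptotic
expansions in $1/\la$, uniformly on bounded subsets of $C^\infty$. From
\eqref{quad}, \eqref{abc} and $a^2+bc=1$ we find
\begin{equation}\label{asym}
\begin{split}
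\theta&=\la-\frac{2\sigma M}\la-\frac{2\sigma P}{\la^2}
-\frac{2\sigma}{\la^3}\fint\big(|u_x|^2+\sigma|u|^4\big)+\cdots,\\
b&=-\frac{2iq}\la-\frac{2q_x}{\la^2}+\frac{2iq_{xx}-4iq^2r}{\la^3}
+\frac{2q_{xxx}-12qrq_x}{\la^4}+\cdots .
\end{split}
\end{equation}

\subsection{The vector fields}
Let $\Gamma$ be a positively oriented simple closed contour, symmetric about
$\R$. Suppose that near $\Gamma$ the branch $\theta$ is analytic,
$\sin\pi\theta\ne0$ and $\theta(\bar\la)=\overline{\theta(\la)}$. For a real
polynomial $\phi=\phi(\theta)$ define
\[
X_\Gamma[\phi](u)=\frac i{4\pi}\oint_\Gamma\phi\,b\,d\la,\qquad
V(z)=\frac1{4\pi}\oint_\Gamma\frac{\phi\,G(\la)}{\la-z}\,d\la .
\]
Since $c(\la)=-\sigma\overline{b(\bar\la)}$, the equation
$\partial_tq=X_\Gamma[\phi]$ is equivalent to
$\partial_tr=-\frac i{4\pi}\oint\phi\,c\,d\la$.

Let $X^K$ be the field with $\phi=\theta^3$ and $\Gamma=\{|\la|=K+\frac12\}$.
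Taking the residue at infinity in \eqref{asym}, we obtain
\begin{equation}\label{limit}
\lim_{K\to\infty}X^K(u)=-u_{xxx}+6\sigma\big((|u|^2-M)u_x-iPu\big),
\end{equation}
uniformly on bounded subsets of $C^\infty$.

\begin{lemma}\label{flows}
\textup{(i)} The fields $X_\Gamma[\phi]$ are Hamiltonian and commute with each
other. Their flows are global for $L^2$ data, preserve each space $H^\vs$,
$\vs\ge0$, and conserve $\Delta(z)$ for all $z$. Moreover
$\partial_tN(z)=[V(z),N(z)]$.

\textup{(ii)} The flows of $X_\Gamma[1]$ and $X_\Gamma[\theta-k]$, $k\in\Z$, are
$2\pi$-periodic.
\end{lemma}

\begin{proof}
(i) From $\partial_xG=[U(\la),G]$ we get
\begin{equation}\label{zc}
\partial_tU(z)=\partial_xV(z)-[U(z),V(z)].
\end{equation}
Hence $\partial_tT(x,y)=V(x)T-TV(y)$, which gives the equation for $N$ and the
conservation of $\Delta$. By \eqref{var}, the Hamiltonian is a constant multiple
of $\oint\Theta(\theta)\,d\la$, where $\Theta'=\phi$. Each such Hamiltonian is
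conserved by each flow, so the fields commute. The mass is conserved, because
$\partial_t(qr)=-\frac i{4\pi}\oint\phi\,\partial_xa\,d\la$. Finally, $\theta$ on
$\Gamma$ is constant in time, and $\partial_xN=[U,N]$ shows that $u\mapsto N$ is
analytic and bounded on bounded sets from $H^\vs$ to $H^{\vs+1}$. This gives
global existence and persistence of regularity.

(ii) For $\phi=1$ this is the periodicity of the flow of an action variable. We
give a direct proof, valid for both signs. Let $V_+$ and $V_-$ be the restrictions
of $V$ to the inside and the outside of $\Gamma$. Both continue across $\Gamma$,
and $V_+-V_-=\frac i2\phi G$ there. Solve $\partial_tY_\pm=V_\pm Y_\pm$ with
$Y_\pm|_{t=0}=I$. By (i) we have $G=Y_-G|_{t=0}Y_-^{-1}$ on $\Gamma$, and so
\[
Y_-^{-1}Y_+=\exp\big(\tfrac{it}2\phi\,G|_{t=0}\big)\quad\text{on }\Gamma.
\]
At $t=2\pi$ the right side equals $-I$ or $(-1)^k\cM|_{t=0}$, which is entire and
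invertible. Thus $Y_-$ extends to an entire function of $z$. It tends to $I$ at
infinity, so $Y_-=I$ at $t=2\pi$, for every $x$.

By \eqref{zc}, the matrix $W=\partial_xY_--UY_-+Y_-U|_{t=0}$ solves
$\partial_tW=V_-W$. It vanishes at $t=0$, hence for all $t$. Therefore
$U|_{t=2\pi}=U|_{t=0}$.
\end{proof}

\subsection{A slowly moving observable}
Fix $z=-i\ka\notin\Gamma$ with $\Delta(z)^2\ne1$, and let $w=w(z)$ be the solution
of \eqref{riccati} associated with $\theta(z)$. Define $\beta$, $f$ and $F_n$ by
\[
\partial_x\beta=qw-\fint qw,\qquad\fint\beta=0,\qquad f=we^{2\beta},\qquad
F_n=i(n+z)\hat f(n).
\]
By \eqref{riccati},
\begin{equation}\label{Fr}
F_n-\hat r(n)=i(n+z)\big(w(e^{2\beta}-1)\big)^\wedge(n)-\widehat{qw^2}(n).
\end{equation}
We shall see that the right side is small for large $\ka$. The factor
$e^{2\beta}$ is what produces the denominator $(\la-z)^2$, in place of $\la-z$,
in the next lemma. For a matrix $S$ write $h(S)=S_{21}-2wS_{11}-w^2S_{12}$.

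\begin{lemma}\label{obs}
Let $X=X_\Gamma[\phi]$ and $\Theta'=\phi$, and put
\[
S=\frac1{4\pi}\oint_\Gamma\frac{\phi\,G}{(\la-z)^2}\,d\la,\qquad
Z=\frac1{4\pi}\oint_\Gamma\frac{\Theta(\theta)}{(\la-z)^2}\,d\la .
\]
Then
\begin{equation}\label{Xf}
Xf=i\big(\partial_x+i\theta(z)\big)\big(e^{2\beta}h(S)\big)
-2if\fint q\,h(S)-2Zf .
\end{equation}
\end{lemma}

\begin{proof}
By linearity we first compute the contribution of a single $\la$, for which
$\partial_tq=ib$ and $V=G(\la)/(\la-z)$. Write $h=h(G)=c-2aw-bw^2$. Since $(1,w)$
is an eigenvector of $N(z)$, Lemma \ref{flows} gives $\partial_tw=h/(\la-z)$. From
\eqref{abc} and \eqref{riccati},
\begin{align}
\partial_x(a+bw)&=qh+i(\la-z)bw,\label{id1}\\
\partial_xh+(2qw+iz)h&=-i(\la-z)(c+bw^2).\label{id2}
\end{align}
By \eqref{id1}, $\partial_t(qw)=\partial_x(a+bw)/(\la-z)$. This determines
$\partial_t\beta$, and we get
\[
\partial_tf=\frac{e^{2\beta}(c+bw^2)}{\la-z}-\frac{2f}{\la-z}\fint(a+bw).
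\]
In the first term we use \eqref{id2} and $2qw+iz=2\partial_x\beta+i\theta(z)$. In
the second we use $\fint a=\partial_\la\theta$, from \eqref{var}, and
$\fint bw=i(\la-z)^{-1}\fint qh$, from \eqref{id1}. The result is
\[
\partial_tf=\frac{i(\partial_x+i\theta(z))(e^{2\beta}h)-2if\fint qh}{(\la-z)^2}
-\frac{2f\,\partial_\la\theta}{\la-z}.
\]
Multiply by $\phi/4\pi$, integrate over $\Gamma$, and integrate the last term by
parts.
\end{proof}

\section{Conserved quantities}\label{sec:cons}

\subsection{Compactness of isospectral sets}

\begin{prop}\label{compact}
Let $2\le p<\infty$. There are bounded open sets $\cU_\ka\subset\FL^p$,
$\ka=1,2,\dots$, on which Lemma \ref{ric} applies for $|\Im\la|\ge\ka$, such that:
\begin{enumerate}
\item[(i)] every bounded set is contained in some $\cU_\ka$;
\item[(ii)] if $\cK\subset\cU_\ka$ is compact, then so is the set $\cK^*$ of all
$u\in\cU_\ka$ whose function $\theta$ agrees on $\{|\Im\la|\ge\ka\}$ with that of
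some element of $\cK$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $m_j^2=\ka^{-1}\sum_{j\ka\le k<(j+1)\ka}|\hat u(k)|^2$ and
$\tilde m=m*\langle\cdot\rangle^{-1}$. Then
\[
\ka^{-1/2}\|u\|_p\le\|m\|_{\ell^p}\le\ka^{-1/p}\|u\|_p,\qquad
\|\tilde m\|_{\ell^{3p/2}}\lesssim\|m\|_{\ell^p},
\]
and $d(\la)\lesssim\|m\|_{\ell^p}$ for $|\Im\la|\ge\ka$. So Lemma \ref{ric}
applies there if $\|m\|_{\ell^p}\le\delta$, with $\delta$ small.

At $\la_j=(j+i)\ka$, the Cauchy--Schwarz inequality on each block gives
$e\lesssim\tilde m_j$ and $\|q\,\cR^tq\|_\infty\lesssim\|m\|_{\ell^\infty}\tilde m_j$.
By \eqref{quad},
\[
\mathcal E_j:=\sigma\big(\Im\theta(\la_j)-\ka\big)
=\sum_k\frac{2\ka|\hat u(k)|^2}{(k-j\ka)^2+\ka^2}
+O\big(\|m\|_{\ell^\infty}\tilde m_j^3\big).
\]
The sum lies between $m_j^2$ and $C(m^2*\langle\cdot\rangle^{-2})_j$. Hence
$u\mapsto\mathcal E$ is continuous into $\ell^{p/2}$, and for small $\delta$
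\[
\tfrac12\|m\|_{\ell^p}^2\le\|\mathcal E\|_{\ell^{p/2}}\le C\|m\|_{\ell^p}^2 .
\]
Define
$\cU_\ka=\{\|m\|_{\ell^p}<\delta,\ \|\mathcal E\|_{\ell^{p/2}}<\delta^2/8\}$. Then
(i) holds. Also $\|m\|_{\ell^p}<\delta/2$ on $\cU_\ka$, which shows that $\cK^*$
is closed.

It remains to show that
$\eta=\lim_{L\to\infty}\sup_{\cK^*}\|m\|_{\ell^p(|j|>L)}$ vanishes. The tails of
$\mathcal E$ tend to zero uniformly on $\cK$, and hence on $\cK^*$. Splitting the
convolution gives
$\|\tilde m\|_{\ell^{3p/2}(|j|>L)}\lesssim\|m\|_{\ell^p(|j|>L/2)}+o(1)$. Since
$m_j^2\le\mathcal E_j+C\delta\tilde m_j^3$, we obtain $\eta^2\le C\delta\eta^3$.
As $\eta\le\delta$, this forces $\eta=0$.
\end{proof}

The set $\cK^*$ is a compact subset of the open set $\cU_\ka$, so a trajectory
that conserves $\theta$ cannot leave it.

\subsection{Energies of fractional order}
For $0<s<1$ fix $p\ge2$ and $\gamma$ with $0<\gamma<\frac12+\frac1p-s$. Let $B$ be
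the space with norm $\|u\|_p+\|u\|_*$, where
\[
\|u\|_*=\sum_LL^{-\gamma}\|Q_Lu\|_{L^\infty}.
\]
For $s\ge1$ let $p=2$ and $B=H^{s-1/2-\delta_s}$, with $\delta_s>0$ small.

\begin{prop}\label{energy}
Let $s,A>0$ and let $\ka_1$ be large. There is a real valued analytic function
$R_s$ on $\{u\in B:\|u\|_p<A\}$, bounded on bounded sets, such that for $u\in H^s$
the quantity $\|u\|_{H^s}^2+R_s(u)$ depends only on the values $\theta(\pm i\ka)$,
$\ka\ge\ka_1$. If $s<1$, then for every $\eta>0$
\begin{equation}\label{subq}
|R_s(u)|\le C_\eta+\eta\|u\|_*^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{quad},
\[
\mathcal A(\ka):=\frac{\sigma\ka}{4i}\big(\theta(i\ka)-\theta(-i\ka)-2i\ka\big)
=\sum_k\frac{\ka^2|\hat u(k)|^2}{k^2+\ka^2}+\mathcal A^\sharp(\ka),
\]
where $\mathcal A^\sharp(\ka)=\frac{\sigma\ka}{4i}(\cN(i\ka)-\cN(-i\ka))$. With
$n=\lfloor s\rfloor$, define $c_1,\dots,c_{n+2}$ by
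\[
\varpi(\xi):=\frac{\xi^{2n+2}}{\prod_{l=1}^{n+2}(\xi^2+l^2)}
=\sum_l\frac{c_l\,l^2}{\xi^2+l^2}.
\]
Expanding at $\xi=0$ gives $\sum_lc_ll^{-2i}=0$ for $0\le i\le n$. Choose $C_s$ so
that $C_s\int_0^\infty\ka^{2s-1}\varpi(k/\ka)\,d\ka=|k|^{2s}$. Then
\[
C_s\int_{\ka_1}^\infty\ka^{2s-1}\sum_lc_l\mathcal A(l\ka)\,d\ka
=\|u\|_{H^s}^2+R_s(u),
\]
where
\begin{equation}\label{Rs}
R_s=\sum_kO\big(\langle k\rangle^{2s-2}\big)|\hat u(k)|^2
+C_s\int_{\ka_1}^\infty\ka^{2s-1}\sum_lc_l\mathcal A^\sharp(l\ka)\,d\ka .
\end{equation}
The quadratic form is bounded on $\FL^p$ if $s<1$, and on $B$ if $s\ge1$. We show
that the integral converges uniformly on bounded sets, which also gives
analyticity. Constants may depend on $A$.

\emph{The case $s<1$.} Let $\la=\pm i\ka$. Fix $\alpha\in(\frac12-\frac1p,\frac12)$
and put $\|g\|_{(\pm\alpha)}=\|(\ka+|k|)^{\pm\alpha}\hat g\|_{\ell^2}$. We have the
standard product estimate
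\[
\|g_1g_2\|_{(\alpha)}\lesssim\|g_1\|_{L^\infty}\|g_2\|_{(\alpha)}
+\|g_2\|_{L^\infty}\|g_1\|_{(\alpha)} .
\]
Since $\|r-qw^2\|_p\lesssim1$, H\"older's inequality gives
\[
\|q\|_{(-\alpha)}\lesssim\ka^{\frac12-\frac1p-\alpha},\qquad
\|w\|_{(\alpha)}+\|\cR^tq\|_{(\alpha)}\lesssim\ka^{\alpha-\frac12-\frac1p}.
\]
The convolution kernel of $\cR$ is bounded, and its $(\alpha)$-norm is
$O(\ka^{\alpha-1/2})$. Pairing $q$ with $w^2$ times this kernel gives
$\|\cR(qw^2)\|_{L^\infty}\lesssim\ka^{-1/p}\|w\|_{L^\infty}$. For large $\ka_1$ it
follows that
\[
\|w\|_{L^\infty}\le2y,\qquad y:=\|\cR r\|_{L^\infty}+\|\cR^tq\|_{L^\infty}.
\]
Pairing $q$ with $(\cR^tq)w^2$ now gives $|\cN|\lesssim\ka^{-2/p}y^2$.

The operators $\cR$ and $\cR^t$ have norm $O((\ka+L)^{-1})$ on $Q_LL^\infty$, so
$y\lesssim\min(1,\ka^{\gamma-1}\|u\|_*)$. The integrand in \eqref{Rs} is therefore
\[
O\big(\ka^{2s-2/p}\min(1,\ka^{2\gamma-2}\|u\|_*^2)\big).
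\]
This is integrable by the choice of $\gamma$. Using the first bound for
$\ka\le\ka_2$ and the second for $\ka>\ka_2$, with $\ka_2$ large, gives
\eqref{subq}.

\emph{The case $s\ge1$.} Expand $\cN=\sum_{j\ge2}\cN_j$ into homogeneous parts of
degree $2j$. On the ball $\|u\|_2\le c\ka^{1/2}$ the function $\cN$ is analytic and
$O(\ka^{1/2})$. By Cauchy's estimates the terms with $j>j_0$ sum to
$O(\ka^{-j_0})$, which suffices if $j_0>2s+1$.

Let $2\le j\le j_0$. Iterating $w=\cR(r-qw^2)$ shows that $\cN_j$ is a finite
combination of $2j$-linear forms in $q,r$ with multipliers
$\prod_{i=1}^{2j-1}(\la+\xi_i)^{-1}$. Here the input frequencies satisfy
$k_1+\dots+k_{2j}=0$, and each $\xi_i$ is a sum of some of them, up to sign. Put
$k^*=\max\langle k_i\rangle$.

The corresponding multiplier of $\mathcal A^\sharp(\ka)$ is $O(\ka^{2-2j})$ and
even in $\ka$. For $\ka\gg k^*$ it is a power series in $\ka^{-2}$, in which the
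coefficient of $\ka^{-2i}$ is $O((Ck^*)^{2i+2-2j})$. The combination with weights
$c_l$ cancels the terms with $i\le n$. Its multiplier is therefore
$O(\ka^{2-2j}(k^*/\ka)^\nu)$ for every $0\le\nu\le\max(2n+4-2j,0)$. Take
$\nu=\max(2s+\eta_0+2-2j,0)$ with $\eta_0=\min(\frac12,2n+2-2s)>0$. The multiplier
is then
\[
O\big(\ka^{-2s-\eta_0}(k^*)^{2s-3/2}\big),
\]
which is integrable against $\ka^{2s-1}d\ka$.

The two largest frequencies are comparable, and we estimate the corresponding
factors in $B$. This leaves a gain $(k^*)^{-1/2+2\delta_s}$. For the other factors
we use $\sum\langle k\rangle^{-2\delta_s}|\hat u(k)|\lesssim\|u\|_B$. The form is
thus $O(\|u\|_B^{2j})$ as soon as $4j_0\delta_s\le\frac12$.
\end{proof}

\begin{cor}\label{Hs}
For $s\ge0$, every flow of Lemma \ref{flows} satisfies
$\|u(t)\|_{H^s}\le C(s,\|u(0)\|_{H^s})$, with a bound independent of $t$ and of
the flow.
\end{cor}

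\begin{proof}
For $s=0$ the mass is conserved. For $s>0$ take $p=2$ and
$s'=\max(s-\frac14,0)$. If $s<1$, choose $\gamma$ with $\gamma+s'>\frac12$. In all
cases $H^{s'}\subset B$, so Proposition \ref{energy} reduces the claim for $s$ to
the claim for $s'$.
\end{proof}

\section{Proof of Theorem \ref{det}}\label{sec:det}

Let $\cK\subset\FL^p$ be compact. After adding the Fourier truncations of its
elements we may assume that smooth functions are dense in $\cK$. Choose
$\cU_\ka\supset\cK$, and then $K_0$ for the compact set $\cK^*$. For $|k|>K_0$ let
$X_k[\phi]$ be the field with contour $\Gamma_k=\{|\la-k|=\frac13\}$. By Cauchy's
theorem, for $K'>K\ge K_0$,
\[
X^{K'}-X^K=\sum_{K<|k|\le K'}X_k[\theta^3].
\]
All these fields are analytic near $\cK^*$, with values in $\FL^1$. By density
they commute and conserve $\theta$, so their flows are global on $\cK^*$. We write
$\Phi_K(t)=e^{tX^K}$.

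\begin{prop}\label{tail}
Let $Y=\sum_{|k|>K}\gamma_kX_k[\theta^3]$ be a finite sum with real coefficients
$|\gamma_k|\le1$. As $K\to\infty$ we have $\|e^{tY}u-u\|_p\to0$, uniformly in $Y$,
in $|t|\le t_0$, and in $u$ in the closure of $\cK^*\cap C^\infty$.
\end{prop}

\begin{proof}
We may assume that $u$ is smooth. As $\cK^*$ is compact, it suffices to prove the
convergence of each coefficient $\hat r(n)$. Take $z=-i\ka'$ with $\ka'$ large. On
$\cK^*$ we have $\|\beta\|_1\lesssim\|qw\|_p\lesssim\|w\|_1\lesssim(\ka')^{-1/p}$
and $\|w\|_\infty\lesssim1/\ka'$. By \eqref{Fr},
\[
|F_n-\hat r(n)|\lesssim\langle n\rangle(\ka')^{-1/p}.
\]
It is therefore enough to prove the convergence of $F_n$, for fixed $n$ and $\ka'$.

Let $\phi=(\theta-k)^j$ with $0\le j\le3$, and $\Theta=(\theta-k)^{j+1}/(j+1)$. The
integrals $S$ and $Z$ over $\Gamma_k$ vanish if $\theta$ is replaced by $\la$ and
$G$ by $\operatorname{diag}(1,-1)$. Lemma \ref{ric} therefore gives
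$\|S\|_1+|Z|\lesssim e_k/k^2$, where $e_k=\sum_l|\hat u(l)|/\langle l-k\rangle$. By
Lemma \ref{obs},
\begin{equation}\label{speed}
\big|X_k[(\theta-k)^j]F_n\big|\lesssim e_k/k^2\quad\text{on }\cK^*\cap C^\infty .
\end{equation}
Now use \eqref{cube} and commutativity. The map $e^{tY}$ is a composition of flows
of the fields $X_k[1]$ and $X_k[\theta-k]$ with the time $t$ flow of
\[
Y'=\sum\gamma_kX_k\big[3k(\theta-k)^2+(\theta-k)^3\big].
\]
By Lemma \ref{flows}(ii), the times in the former can be reduced modulo $2\pi$.
Since $e_k\lesssim1$, these flows change $F_n$ by $O(\sum_{|k|>K}k^{-2})$ in total.
Finally $\|e_k\|_{\ell^{2p}}\lesssim\|u\|_p$, so
\[
|Y'F_n|\lesssim\sum_{|k|>K}\frac{e_k}{|k|}\lesssim K^{-1/(2p)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
We have $\Phi_{K'}(t)=e^{t(X^{K'}-X^K)}\Phi_K(t)$. By Proposition \ref{tail},
$\Phi_K(t)u$ converges to a limit $\Phi(t)u\in\cK^*$, uniformly on
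$[-t_0,t_0]\times\cK$. Since $\cK$ is an arbitrary compact set, $\Phi$ is
continuous and inherits the group law.

For smooth $u$, Corollary \ref{Hs} bounds $\Phi_K(t)u$ in every $H^m$, uniformly in
$K$. By \eqref{limit}, $\Phi(t)u$ is then the classical solution of \eqref{mkdv2}.
Uniqueness of $\Phi$ follows by density.

The $H^s$ bound passes to the limit. To prove continuity in $H^s$, $s>0$, let
$u_j\to u$ in $H^s$ and $t_j\to t$. By interpolation,
$\Phi(t_j)u_j\to\Phi(t)u$ in $H^{s'}$, with $s'$ as in Corollary \ref{Hs}. The
quantity $\|\cdot\|_{H^s}^2+R_s$ is conserved and $R_s$ is continuous on $H^{s'}$.
Hence the $H^s$ norms converge, and the convergence holds in $H^s$.
\end{proof}

\section{Weighted Gaussian measures and proof of Theorem \ref{prob}}\label{sec:prob}

\begin{lemma}\label{liouville}
Let $B$ be one of the spaces of Proposition \ref{energy}, or $H^{1/4}$. Let $\mu$
be a Gaussian measure on $B$ with independent Fourier coefficients, of densities
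proportional to $e^{-\omega_k|\hat u(k)|^2}$. Let $X$ be a finite real combination
of the fields $X_\Gamma[\phi]$ and $R$ a $C^1$ function, both defined on an open
subset of $B$. Assume that $X$ conserves $\sum\omega_k|\hat u(k)|^2+R(u)$ at smooth
points, and put $d\nu=e^{-R}d\mu$. Then $\nu(\cK)\le\nu(e^{tX}\cK)$ for every
compact $\cK\subset B$ whose trajectories stay in the open set up to time $t$.
\end{lemma}

\begin{proof}
The field $X$ is locally Lipschitz on $B$, since it takes values in $\FL^1\subset B$
in the case $s<1$, and gains a derivative in the Sobolev case. Also $\Pi_L\to I$
strongly on $B$. By Gronwall's lemma, the flow $\Xi_L$ of
$\dot u=\Pi_LX(\Pi_Lu)$ converges to that of $X$, uniformly on $\cK$ up to time
$t$.

The flow $\Xi_L$ fixes the high modes. It is Hamiltonian in the low modes, so it
preserves their Lebesgue measure. With $u_L=\Pi_Lu$, the hypothesis at the smooth
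point $u_L$ gives
\[
\frac d{dt}\Big(\sum\omega_k|\hat u_L(k)|^2+R(u_L)\Big)
=-dR(u_L)\big[(I-\Pi_L)X(u_L)\big].
\]
By compactness the right side tends to zero uniformly, and so does
$R(u_L)-R(u)$. The change of variables formula yields
$\nu(\cK)=(1+o(1))\,\nu(\Xi_L(t)\cK)$. The sets $\Xi_L(t)\cK$ lie in neighborhoods
that shrink to the compact set $e^{tX}\cK$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prob}]
The flows for different $p$ agree on common data, so we take $p=2$ if $s>\frac12$.
If $s<1$, choose $\gamma$ with
$\max(0,\frac12-s)<\gamma<\frac12+\frac1p-s$. The standard bound
$\E\|Q_Lu\|_{L^\infty}\lesssim L^{1/2-s}\log^{1/2}(2L)$ shows that $\mu_s(B)=1$ for
$s<1$. For $s\ge1$ this is clear.

Fix $\ka$. Apply Proposition \ref{energy} on a ball containing $\cU_\ka$, with
$\ka_1\ge\ka$, and put
\[
d\nu=\mathbf 1_{\cU_\ka}e^{-R_s}d\mu_s .
\]
If $s<1$, this measure is finite, by \eqref{subq} and Fernique's theorem
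\cite{Bog}: $\E e^{\eta\|u\|_*^2}<\infty$ for some $\eta>0$. If $s\ge1$, it is
finite on the balls of $B$.

Let $\cK\subset B\cap\cU_\ka$ be compact in $B$. By Lemma \ref{liouville},
$\nu(\cK)\le\nu(\Phi_K(t)\cK)$ for large $K$. The sets $\Phi_K(t)\cK$ lie in a fixed
set of finite measure; for $s\ge1$ this uses Corollary \ref{Hs}. They also lie in
$\FL^p$-neighborhoods that shrink to $\Phi(t)\cK$. Hence
$\nu(\cK)\le\nu(\Phi(t)\cK)$. By inner regularity this holds for all Borel sets,
and replacing $t$ by $-t$ shows that $\nu$ is invariant.

Up to a null set, $\cU_\ka$ is a countable union of invariant sets of finite
$\nu$-measure. For $s<1$ we take $\cU_\ka$ itself. For $s\ge1$ we take the sets
$\{u\in\cU_\ka:\sup_t\|\Phi(t)u\|_B\le j\}$. We obtain countably many finite
invariant measures, each equivalent to the restriction of $\mu_s$ to an invariant
set, and these sets exhaust $\mu_s$ as $\ka$ varies. A suitably weighted sum is a
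probability measure $\rho_s$ satisfying (i) and (ii).

For (iii), note that $\rho_s$, $M$ and $P$ are invariant under the group $\T^2$ of
translations and phase rotations. The map \eqref{gauge} moves $u$ by an element of
$\T^2$ that depends only on $M$ and $P$, so it is constant on each orbit of $\T^2$.
Averaging over $\T^2$ shows that this map preserves $\rho_s$.
\end{proof}

\section{White noise and proof of Theorem \ref{white}}\label{sec:white}

In this section $\sigma=1$.

\subsection{Spectral gaps}
We use the following standard facts for $u\in L^2$; see \cite{GK,KM}. The zeros of
$\Delta^2-1$ are real. The set $\{\la\in\R:|\Delta|\ge1\}$ is a union of disjoint
compact intervals $\fg_k$, $k\in\Z$, and $N$ vanishes at any $\fg_k$ that reduces
to a point. The function $\theta$ extends analytically to the complement of the
gaps, is real and increasing between them, and satisfies
$|\Im\theta|\ge|\Im\la|$. On $\fg_k$,
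\[
\theta(\la\pm i0)=k\pm i\tau(\la),\qquad\cosh\pi\tau=(-1)^k\Delta,\quad\tau\ge0 .
\]
Write $\vartheta=\Re\theta$ on $\R$. It is continuous and nondecreasing. Let
$\zeta_k$ be the point where $\vartheta=k+\frac12$.

We now define $X_k[\phi]$ for all $k$. As $\Gamma_k$ we take the rectangle with
vertical sides through $\zeta_{k-1},\zeta_k$ and horizontal sides on
$\Im\la=\pm1$. For large $|k|$ this gives the same field as before, and
$X^K=\sum_{|k|\le K}X_k[\theta^3]$ for large $K$. The fields of a gap reduced to a
point vanish. For an open gap we collapse the contour. If $g$ is analytic inside
$\Gamma_k$, then
\begin{equation}\label{collapse}
\frac1{4\pi}\oint_{\Gamma_k}\frac{(\theta-k)^jg}{\sin\pi\theta}\,d\la=
\begin{cases}\displaystyle\frac{i(-1)^k}{2\pi}\int_{\fg_k}
\frac{(i\tau)^jg}{\sinh\pi\tau}\,d\la,&j\text{ even},\\[2mm]0,&j\text{ odd}.
\end{cases}
\end{equation}
In particular $X_k[\theta^3]=k^3X_k[1]+kX_k[3(\theta-k)^2]$.

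Let $\fg_k=[\la_-,\la_+]$. The maximum principle on
$(\C\setminus\R)\cup(\la_-,\la_+)$ gives
$|\Im\theta|\ge|\Im\sqrt{(\la-\la_-)(\la-\la_+)}|$. Hence
$\tau^2\ge(\la-\la_-)(\la_+-\la)$, and
\begin{equation}\label{gapint}
\int_{\fg_k}\frac{d\la}{\sinh\pi\tau}\le1,\qquad
\int_{\fg_k}\tau\,d\la\le\sup_{\fg_k}\Delta^2 .
\end{equation}

For $\Im z=-\ka<0$ let $\psi$ be the Floquet solution that decays at $-\infty$.
Then
\begin{equation}\label{n}
\mathfrak n:=|\psi_1|^2-|\psi_2|^2\quad\text{satisfies}\quad
\partial_x\mathfrak n=\ka|\psi|^2 .
\end{equation}
So $\mathfrak n>0$, and $w=\psi_2/\psi_1$ is a periodic solution of \eqref{riccati}
with $|w|<1$. By analytic continuation, the first formula in \eqref{thetaG} holds
for all such $z$. Thus $\pi\Re\theta(z)$ is the increment of $\arg\psi_1$ over a
period.

For real $\la$ we have $T_{22}=\overline{T_{11}}$ and $|T_{11}|^2=1+|T_{12}|^2$. Let
$\pi A(\la)$ be the increment of $\arg T_{11}(x,0;\la)$ over $0\le x\le2\pi$. Since
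$\psi_1(x)/\psi_1(0)=T_{11}+T_{12}w(0)$, letting $z\to\la$ gives
\begin{equation}\label{rot}
|\vartheta(\la)-A(\la)|\le\tfrac12 .
\end{equation}

\subsection{The interpolating measures}
Let $\mu^\eps$ be the law of $u_\eps$, $0<\eps\le1$. Its covariance is
\[
\E\,q(x)r(y)=C_\eps(x-y),\qquad
C_\eps(x)=\frac\pi\eps\sum_{j\in\Z}e^{-|x+2\pi j|/\eps}\ge0,\qquad\fint C_\eps=1 .
\]
Let $\nu_\eps$ be the probability measure proportional to
$\exp(-\eps^2\fint|u|^4)\,d\mu^\eps$. By Wick's theorem, $\eps^2\fint|u_\eps|^4$ has
bounded mean and variance $O(\eps)$. Hence
\begin{equation}\label{TV}
\nu_\eps\le C\mu^\eps,\qquad\|\nu_\eps-\mu^\eps\|_{TV}\to0\quad\text{as }\eps\to0 .
\end{equation}
By \eqref{asym}, all our fields conserve $M+\eps^2\fint(|u_x|^2+|u|^4)$. Apply Lemma
\ref{liouville} with $B=H^{1/4}$, at times $t$ and $-t$. It shows that $\nu_\eps$ is
invariant under the flow of every finite real combination of the $X_k[\phi]$.

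Fix an even smooth function $0\le\chi_0\le1$, equal to $1$ on $[-1,1]$ and supported
in $[-2,2]$. For dyadic $K$ put
\[
\tilde X^K=\sum_k\chi_0(k/K)X_k[\theta^3],\qquad\tilde\Phi_K(t)=e^{t\tilde X^K}.
\]
By Proposition \ref{tail}, $\tilde\Phi_K(t)u\to\Phi(t)u$ for every $u\in L^2$. So
$\Phi(t)$ preserves $\nu_\eps$ too. Theorem \ref{white} will follow from the next
two propositions.

\begin{prop}\label{high}
For $m<\infty$, $|t|\le t_0$ and $n\in\Z$, uniformly in $\eps$,
\[
\big\|\big(\Phi(t)u-\tilde\Phi_K(t)u\big)^\wedge(n)\big\|_{L^m(\nu_\eps)}
\lesssim\langle n\rangle^2K^{-1/250}.
\]
\end{prop}

\begin{prop}\label{low}
For fixed $K$, $t$ and $n$, the coefficient $(\tilde\Phi_K(t)u_\eps)^\wedge(n)$
converges in probability as $\eps\to0$.
\end{prop}

\subsection{Gaussian estimates}
We write $Y=\cO(\alpha)$ if $\|Y\|_{L^m(\mu^\eps)}\le C_m\alpha$ for every
$m<\infty$, uniformly in $\eps$ and in the free parameters. Such bounds can be
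multiplied, by H\"older's inequality, and integrated, by Minkowski's.

Let $\partial_{q(y)}$ and $\partial_{r(y)}$ be the functional derivatives with
respect to $dy$, and let $|DY|$ be the $L^2_y$ norm of
$(\partial_{q(y)}Y,\partial_{r(y)}Y)$. For a random field $Y(x)$ put
\[
\cT Y(x)=\int_\T C_\eps(x-y)\,\partial_{r(y)}Y(x)\,dy .
\]
The operator $\cT$ obeys the Leibniz rule, and Gaussian integration by parts gives
$\E\,\cT Y(x)=\E\,q(x)Y(x)$. We use two standard inequalities \cite{Bog,Nu}, whose
constants are uniform because the covariance operators are uniformly bounded on
$L^2$. The first is the Gaussian Poincar\'e inequality in $L^m$:
\begin{equation}\label{poincare}
|DY|=\cO(\alpha)\quad\Longrightarrow\quad Y-\E Y=\cO(\alpha).
\end{equation}
The second is Meyer's inequality for the Skorokhod integral $\fint(qY-\cT Y)$:
\begin{equation}\label{meyer}
|Y(x)|+|DY(x)|=\cO(\alpha)\quad\Longrightarrow\quad
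\fint qY=\fint\cT Y+\cO(\alpha).
\end{equation}

\begin{lemma}\label{transfer}
\textup{(i)} For $\Im\la\le L$ and $0\le x-y\le4\pi$, with constants depending on
$L$,
\[
e^{-i\la(x-y)/2}\,T(x,y;\la)=\operatorname{diag}\big(1,e^{-i\la(x-y)}\big)
+\cO\big(|x-y|^{1/2}\big).
\]
\textup{(ii)} As $\eps\to0$, the transfer matrix of $u_\eps$ converges in
probability, locally uniformly in $(x,y,\la)$.

\noindent\textup{(iii)} For $\la\in\R$, both $A(\la)-\la$ and $\vartheta(\la)-\la$
are $\cO(1)$.
\end{lemma}

\begin{proof}
(i) Expand the left side in its Dyson series. Each entry $I_n$ of the $n$-th term
is an integral of $n$ factors $q$ or $r$ over an ordered simplex, against a
deterministic kernel bounded by $C_L$. Let $\xi$ be a real Gaussian process with
covariance $C_\eps$. Since $C_\eps\ge0$, Wick's theorem bounds the even moments of
$|I_n|$ by those of $C_L(\int_y^x\xi)^n/n!$. Hence
\[
\|I_n\|_{L^{2m}(\mu^\eps)}\lesssim\frac{(Cmn|x-y|)^{n/2}}{n!},
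\]
which is summable over $n\ge1$.

(ii) Let $x-y\le2\pi$. By Wick's theorem, $I_n$ is a finite sum of multiple Wiener
integrals with respect to $u$. Their kernels are obtained by integrating some pairs
of variables against $C_\eps$ and mollifying in the others. The contracted kernels
are uniformly bounded. They converge almost everywhere, because $C_\eps/2\pi$ is an
even approximate identity and the original kernel is a smooth function times the
indicator of a simplex. So each $I_n$ converges in $L^2_\omega$, and the series
converges by the bound in (i). Local uniformity follows from (i), the cocycle
property, Kolmogorov's criterion and Cauchy's formula.

(iii) By (i) and Kolmogorov's criterion, the $C^{1/4}[0,2\pi]$ norm $H$ of
$x\mapsto e^{-i\la x/2}T_{11}(x,0)$ is $\cO(1)$. This function has modulus at least
one, so the increment of its argument is $O(1+H^4)$. Now use \eqref{rot}.
\end{proof}

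\begin{lemma}\label{weyl}
Let $z=-i\ka$ with $\ka\ge2$. Then $w(x)$, $\beta(x)$ and $|Dw(x)|$ are
$\cO(\ka^{-2/5})$, while $\cT w(x)$, $e^{2\beta(x)}$ and $\theta(z)-z$ are
$\cO(1)$. Moreover
\[
F_n-\hat r(n)=\cO\big(\langle n\rangle\ka^{-1/5}\big).
\]
\end{lemma}

\begin{proof}
For $y\le x$ put $\cG(x,y)=e^{\ka(x-y)}\psi_1(y)^2/\psi_1(x)^2$. By \eqref{n} we have
$\partial_x\mathfrak n\ge\ka\mathfrak n$ and
$\mathfrak n(y)=\ka\int_{-\infty}^y|\psi|^2$. With Jensen's inequality this gives
\[
|\cG(x,y)|\le\frac1{1-|w(y)|^2}\le\ka\int_{y-1/\ka}^y\|T(y,y';z)\|^2dy'=\cO(1).
\]
By Lemma \ref{transfer}(i), for $x-y\le2\pi$,
\[
e^{-\ka(x-y)/2}\frac{\psi(x)}{\psi_1(y)}
=\big(1,\,e^{-\ka(x-y)}w(y)\big)+\cO\big(|x-y|^{1/2}\big).
\]
So $\cG^{-1}=\cO(1)$ for $x-y\le2\pi$, and $\cG=1+\cO(|x-y|^{1/2})$ for all
$y\le x$. Taking $x-y=\ka^{-4/5}$ gives $w(x)=\cO(\ka^{-2/5})$.

Linearizing \eqref{riccati}, we find
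\[
\delta w(x)=\int_{-\infty}^xe^{-\ka(x-y)}\cG(x,y)\,(\delta r-w^2\delta q)(y)\,dy .
\]
Hence $|Dw(x)|=\cO(\ka^{-1/2})$ and $\cT w(x)=c_*+\cO(\ka^{-1/2})$, where
$c_*=\int_0^\infty C_\eps(y)e^{-\ka y}dy$ is deterministic and bounded. By
\eqref{meyer}, for every deterministic $\varphi$ with $|\varphi|\le1$,
\[
\fint\varphi\,qw=c_*\fint\varphi+\cO(\ka^{-2/5}),\qquad
\fint\varphi\,qw^2=\cO(\ka^{-2/5}).
\]
We take for $\varphi$ a constant, a sawtooth function of mean zero, and the
exponentials. This gives $\theta(z)-z=\cO(1)$, $\beta(x)=\cO(\ka^{-2/5})$, and
\[
\hat\beta(j)=\cO\big(\ka^{-2/5}\langle j\rangle^{-1}\big),\qquad
\hat w(j)=\frac{\hat r(j)-\widehat{qw^2}(j)}{i(j+z)}=\cO\big((\ka+|j|)^{-1}\big).
\]
Since $\Im\theta(z)\le-\ka$, we have
$|e^{2\beta(x)-2\beta(y)}|\le|\cG(x,y)|^{-1}$ for $x-2\pi\le y\le x$. As
$\fint\beta=0$, Jensen's inequality in $y$ gives $e^{2\beta(x)}=\cO(1)$.

Finally, $\widehat{w\beta}(n)=\cO(\ka^{-7/5}\log\ka)$ by the two bounds on Fourier
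coefficients, and $w(e^{2\beta}-1-2\beta)=\cO(\ka^{-6/5})$ pointwise. The last
assertion now follows from \eqref{Fr}.
\end{proof}

The next lemma expresses the decorrelation of distant parts of the spectrum.

\begin{lemma}\label{decor}
Let $\Xi$ be a $C^1$ function of two matrices, with
$|\nabla\Xi|\le\alpha(1+|\cdot|)^C$. Let $\fa$ be a deterministic function with
$|\fa|\le K^{-1}\mathbf 1_{[-4K,4K]}$. For $y_0\in[0,2\pi]$ put
\[
W=\int_\R\fa(\la)\,\Xi\big(T(2\pi,y_0;\la),T(y_0,0;\la)\big)\,d\la .
\]
Then $|DW|$ and $W-\E W$ are $\cO(\alpha K^{-1/4})$.
\end{lemma}

\begin{proof}
Let $\Omega(x)=\operatorname{diag}(e^{i\la x/2},e^{-i\la x/2})$ and
$\hat T(x,y)=\Omega(x)^{-1}T(x,y)\Omega(y)$. This is a cocycle, and
$\hat T(x,y)=I+\cO(|x-y|^{1/2})$ by Lemma \ref{transfer}(i). Let $E$ be the matrix
whose only nonzero entry is $E_{21}=1$. For $x'<y<x$,
\[
\partial_{r(y)}T(x,x')=T(x,y)ET(y,x')
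=e^{i\la y}\,\Omega(x)\hat T(x,y)E\hat T(y,x')\Omega(x')^{-1}.
\]
The entries of $\overline T$ are entries of $T$. The chain rule therefore gives
\[
\partial_{r(y)}W=\int\fa(\la)e^{i\la y}\Upsilon(y,\la)\,d\la,
\]
where $\Upsilon=\cO(\alpha)$, and
$\Upsilon(y,\la)-\Upsilon(y',\la)=\cO(\alpha|y-y'|^{1/2})$ if $y,y'$ lie on the same
side of $y_0$.

Divide $[0,y_0]$ and $[y_0,2\pi]$ into $O(K^{1/2})$ intervals of length at most
$K^{-1/2}$, and freeze $\Upsilon$ at a point $y_j$ of each. The error is
$\cO(\alpha K^{-1/4})$. By Plancherel's theorem, the square of the $L^2_y$ norm of
the main term is at most
\[
2\pi\sum_j\int|\fa(\la)|^2|\Upsilon(y_j,\la)|^2d\la=\cO\big(\alpha^2K^{-1/2}\big).
\]
The derivative $\partial_{q(y)}W$ is handled in the same way. We conclude with
\eqref{poincare}.
\end{proof}

\subsection{Proof of Proposition \ref{high}}
Let $\chi(\xi)=\chi_0(\xi/2)-\chi_0(\xi)$. This function is even and supported in
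$1\le|\xi|\le4$. We have
\[
\tilde X^{2K}-\tilde X^K=\sum_k\chi(k/K)k^3X_k[1]+Y,\qquad
Y=\sum_kk\chi(k/K)X_k\big[3(\theta-k)^2\big].
\]
Take $z=-i\ka$ with $\ka=2K^{1/50}$. By Lemmas \ref{obs} and \ref{weyl}, for any
linear combination $X$ of our fields,
\begin{equation}\label{crit}
|S(x)|+|Z|+\Big|\fint q\,h(S)\Big|=\cO(\alpha)\quad\Longrightarrow\quad
XF_n=\cO\big(\langle n\rangle^2\ka^2\alpha\big).
\end{equation}
By Lemmas \ref{transfer} and \ref{weyl} and by \eqref{meyer}, for $|\Im\la|\le1$,
\begin{equation}\label{O1}
|N(x,\la)|+|\Delta(\la)|^2+\Big|\fint q\,h(N(\la))\Big|=\cO(1).
\end{equation}
The three quantities are entire in $\la$. So the same bound holds for their suprema
over any real interval of length one.

\emph{Step 1: the periodic flows.} If $\fg_k$ meets $[j,j+1]$, then
$\vartheta(j)\le k\le\vartheta(j+1)$. By Lemma \ref{transfer}(iii), the probability
of this decays faster than any power of $\langle j-k\rangle$. For $X_k[1]$ we take
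$\Theta=\theta-k$, so that $|Z|\lesssim\int_{\fg_k}\tau|\la-z|^{-2}d\la$. Summing over
$j$ and using \eqref{collapse}, \eqref{gapint} and \eqref{O1}, we obtain the
hypothesis of \eqref{crit} with $\alpha=\langle k\rangle^{-2}$. Thus
\begin{equation}\label{step1}
X_k[1]F_n=\cO\big(\langle n\rangle^2\ka^2\langle k\rangle^{-2}\big).
\end{equation}
The same argument gives $X_k[\theta^3](u)(x)=\cO(\langle k\rangle^3)$, and so
\begin{equation}\label{crude}
\tilde X^K(u)(x)=\cO(K^4).
\end{equation}

\emph{Step 2: reduction of $Y$ to a deterministic weight.} Let
$\cH(\Delta)=(\pi^{-1}\operatorname{arccosh}|\Delta|)^3$ for $|\Delta|\ge1$, and
$\cH=0$ on $[-1,1]$. Its derivative is bounded and H\"older continuous of order
$\frac12$. Take $\Theta=(\theta-k)^3$ on the $k$-th gap and collapse the contours.
The quantities $S$ and $Z$ of the field $Y$ become
\begin{equation}\label{SZ}
S=-\frac i2\int_\R\fa\,\cH'(\Delta)N\,d\la,\qquad
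Z=\frac i{2\pi}\int_\R\fa\,\cH(\Delta)\,d\la,\qquad
\fa=\frac{\vartheta\,\chi(\vartheta/K)}{(\la-z)^2}.
\end{equation}
Put $\fa_0(\la)=\chi(\la/K)/\la$, an odd function. By Lemma \ref{transfer}(iii),
\[
\fa-\fa_0=\cO\big(\ka(K+|\la|)^{-2}\big).
\]
For $K/2\le|\la|\le8K$ this is the mean value theorem. For other $\la$ the difference
vanishes unless $|\vartheta-\la|\gtrsim K+|\la|$, and we use Chebyshev's inequality.

Let $\cH_\eta$ be a mollification of $\cH$ at scale $\eta=K^{-1/10}$. Then
$|\cH-\cH_\eta|+|\cH'-\cH_\eta'|\lesssim\eta^{1/2}$, and the first three derivatives
of $\cH_\eta$ are $O(\eta^{-2})$. By \eqref{O1}, replacing $\fa$ by $\fa_0$ and $\cH$
by $\cH_\eta$ in \eqref{SZ} changes $S(x)$, $Z$ and $\fint q\,h(S)$ by
$\cO(\ka/K+\eta^{1/2})=\cO(K^{-1/20})$. From now on $S$ and $Z$ denote the modified
quantities.

\emph{Step 3: fluctuations.} The entries of $S(0)$ and of $\partial_{r(y_0)}S(0)$, as
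well as $Z$, have the form in Lemma \ref{decor}, with $\alpha\lesssim\eta^{-2}$. Since
$\eta^{-2}K^{-1/4}=K^{-1/20}$, translation invariance gives
\[
|S(x)-\E S(x)|+|DS(x)|+|\cT S(x)-\E\,\cT S(x)|+|Z-\E Z|=\cO(K^{-1/20}).
\]

\emph{Step 4: means.} The measure $\mu^\eps$ is invariant under translations, phase
rotations and conjugation.

For real $\la$ we have $\Delta(\la;\bar u)=\Delta(-\la;u)$. As $\fa_0$ is odd,
$Z(\bar u)=-Z(u)$. Hence $\E Z=0$.

Under $u\mapsto e^{i\gamma}u$ the entries $S_{11},S_{12},S_{21}$ are multiplied by
$1,e^{i\gamma},e^{-i\gamma}$. So $S_{12}$, $S_{21}$, $qS_{11}$ and $qS_{12}$ have mean
zero.

By \eqref{var}, $\fint N_{11}=-\pi^{-1}\partial_\la\Delta$. An integration by parts
gives
\[
\E S_{11}=-\frac i{2\pi}\int\fa_0'\,\E\,\cH_\eta(\Delta)\,d\la=O(K^{-1}).
\]

By \eqref{abc}, $\fint qN_{21}=\fint rN_{12}$. By the formula for $\delta\Delta$, this
equals $(2\pi i)^{-1}\partial_\rho\Delta(\la;\rho u)|_{\rho=1}$. So $\fint qS_{21}$ is a
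constant multiple of $\partial_\rho Z(\rho u)|_{\rho=1}$, which is odd under
conjugation. Hence $\E\,qS_{21}=0$.

In particular $\E\,\cT S=\E\,qS=0$. Together with Step 3, this shows that $S(x)$,
$|DS(x)|$, $\cT S(x)$ and $Z$ are $\cO(K^{-1/20})$. By the Leibniz rule and Lemma
\ref{weyl}, so are $h(S)$, $|Dh(S)|$ and $\cT h(S)$. By \eqref{meyer}, so is
$\fint q\,h(S)$. Now \eqref{crit} gives
\begin{equation}\label{step4}
YF_n=\cO\big(\langle n\rangle^2\ka^2K^{-1/20}\big)
=\cO\big(\langle n\rangle^2K^{-1/100}\big).
\end{equation}

\emph{Step 5: conclusion.} If the flow of $X$ preserves $\nu_\eps$, then
$\|F\circ e^{tX}-F\|_{L^m(\nu_\eps)}\le|t|\,\|XF\|_{L^m(\nu_\eps)}$. These
displacements are subadditive under composition of measure preserving maps. We reduce
the times of the flows of $X_k[1]$ modulo $2\pi$, and use \eqref{TV}, \eqref{step1}
and \eqref{step4}. This gives
\[
\big\|F_n\circ\tilde\Phi_{2K}(t)-F_n\circ\tilde\Phi_K(t)\big\|_{L^m(\nu_\eps)}
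\lesssim\langle n\rangle^2\big(\ka^2K^{-1}+t_0K^{-1/100}\big).
\]
By Lemma \ref{weyl} and invariance, we may replace $F_n$ by
$\hat r(n)=\overline{\hat u(-n)}$ at the cost of $O(\langle n\rangle K^{-1/250})$.
Summing over dyadic scales proves the proposition.\qed

\subsection{Proof of Proposition \ref{low}}
For $g$ analytic near the rectangles and their interiors, put
\[
\ell_\eps(g)=\frac1{4\pi}\sum_k\chi_0(k/K)\oint_{\Gamma_k}
\frac{\theta^3g}{\sin\pi\theta}\,d\la,
\]
computed for the potential $u_\eps$. This functional is constant along the flow
$\tilde\Phi_K$. By Lemma \ref{flows}, for each $x$ we have the closed system
\begin{equation}\label{closed}
\partial_tu=i\,\ell_\eps(N_{12}),\qquad
\partial_tN(z)=\ell_\eps\Big(\la\mapsto\frac{[N(\la),N(z)]}{\la-z}\Big).
\end{equation}
It suffices to compare the solutions along two sequences $\eps,\eps'\to0$. After
passing to subsequences, we may assume that the convergence in Lemma
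\ref{transfer}(ii) is almost sure.

We first show that $\ell_\eps$ converges. The functions $\Delta$ and $A$ converge
locally uniformly, to limits $\Delta_0$ and $A_0$. By Lemma \ref{transfer}(iii) and
Fatou's lemma, $A_0$ is almost surely unbounded above and below. Since
$\Delta=|T_{11}|\cos\pi A$, the entire function $\Delta_0$ is not constant.

By \eqref{rot}, $\zeta_k$ is the only zero of $A-k-\frac12$, and this function changes
sign there. So $\zeta_k$ stays bounded. It converges, since otherwise $\Delta_0$ would
vanish on an interval. By Hurwitz's theorem the zeros of $\Delta_0^2-1$ are real, so
there are none on the limiting rectangles. As $\theta(\zeta_k)=k+\frac12$, the branch
$\theta$ converges near these rectangles. Thus, almost surely, for all large $L$ the
functionals $\ell_\eps$ converge in norm on the space of bounded analytic functions on
$\{|\la|<L-1\}$.

Fix $L$ and work on the event where this holds, whose probability tends to one as
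$L\to\infty$. Let $\|\cdot\|$ be the supremum norm on $\{|z|<L\}$, and let $N_\eps(t,x)$
be the solution of \eqref{closed}. Put
\[
\mathcal I(x)=\int_{-t_0}^{t_0}\big(1+\|N_\eps(t,x)\|^2+\|N_{\eps'}(t,x)\|^2\big)\,dt .
\]
The right side of the equation for $N$ is a bounded quadratic map in this norm. By
Gronwall's lemma,
\[
\sup_{|t|\le t_0}\|N_\eps(t,x)-N_{\eps'}(t,x)\|\le
\big(\|N_\eps(0,x)-N_{\eps'}(0,x)\|+\|\ell_\eps-\ell_{\eps'}\|\big)e^{C\mathcal I(x)},
\]
where $C$ is almost surely finite and independent of $\eps,\eps'$.

By the invariance of $\nu_\eps$, Lemma \ref{transfer}(i) and \eqref{TV}, both
$\mathcal I(x)$ and $\fint\mathcal I$ are bounded in probability. So the left side tends
to zero in probability for each $x$. The bound on $\fint\mathcal I$ gives uniform
integrability, and hence
\[
\fint\int_{-t_0}^{t_0}\|N_\eps-N_{\eps'}\|\,dt\,dx\to0\quad\text{in probability}.
\]
The first equation in \eqref{closed} now gives the proposition.\qed

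\subsection{Proof of Theorem \ref{white}}
By Propositions \ref{high} and \ref{low} and by \eqref{TV}, each coefficient
$(\Phi(t)u_\eps)^\wedge(n)$ converges in probability.

Next we prove tightness. For $|t|,|t'|\le t_0$ with $|t-t'|\le1$, Proposition
\ref{high} and \eqref{crude} give
\[
\big\|\big(\Phi(t)u-\Phi(t')u\big)^\wedge(n)\big\|_{L^m(\nu_\eps)}
\lesssim\langle n\rangle^2K^{-1/250}+K^4|t-t'| .
\]
By invariance the left side is also $O(1)$. We optimize in $K$ and interpolate between
the two bounds. For each $\vs>\frac12$ we obtain $\alpha>0$, independent of $m$, such
that
\[
\|\Phi(t)u-\Phi(t')u\|_{L^m(\nu_\eps;H^{-\vs})}\lesssim|t-t'|^\alpha .
\]
By Kolmogorov's criterion and \eqref{TV}, the paths $\Phi(\cdot)u_\eps$ are bounded in
probability in $C^{\alpha/2}([-t_0,t_0];H^{-\vs})$ as $\eps\to0$. As $\vs>\frac12$ is
arbitrary, they are tight in $C([-t_0,t_0];H^{-\vs})$. Together with the convergence of
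the coefficients, this gives convergence in probability in that space. Call the limit
$\Psi(t)u$.

By \eqref{TV} and the invariance of $\nu_\eps$, the law of $\Phi(t)u_\eps$ differs from
$\mu^\eps$ by $o(1)$ in total variation. Since $\mu^\eps\to\mu_0$ weakly, $\Psi(t)u$ has
law $\mu_0$.

It remains to prove the group law. Given $\eta>0$, choose a continuous map
$\mathfrak h:H^{-\vs}\to H^{-\vs}$ with $\mu_0(\|\mathfrak h-\Psi(t)\|>\eta)<\eta$. Since
$(u_\eps,\Phi(t)u_\eps)\to(u,\Psi(t)u)$ in probability, we have
$\mu^\eps(\|\mathfrak h-\Phi(t)\|>2\eta)<2\eta$ for small $\eps$. We may apply this at the
point $\Phi(t')u_\eps$, whose law is close to $\mu^\eps$ in total variation. Thus
\[
\big\|\Phi(t+t')u_\eps-\mathfrak h(\Phi(t')u_\eps)\big\|\le2\eta
\]
outside an event of probability $3\eta$. Let $\eps\to0$ and use that $\Psi(t')$ preserves
$\mu_0$. We find $\|\Psi(t+t')u-\Psi(t)\Psi(t')u\|\le3\eta$ outside an event of
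probability $4\eta$. As $\eta$ is arbitrary, the theorem follows.\qed

\end{document}
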